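\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Real rationally connected threefolds]{Comessatti's theorem for real rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $W$ be a smooth projective rationally connected threefold over $\R$ with $W(\R)$ orientable. We prove that every prime summand of every component of $W(\R)$ is Seifert fibred, with at most four multiple fibres, over an orbifold which is not both orientable and hyperbolic. For instance, the product of a circle and an orientable surface of genus at least two never occurs.

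Catanese and Mangolte had obtained these restrictions when $W$ is fibred by rational curves. We remove that hypothesis by showing that the aspherical manifolds which come from terminal Fano threefolds and from Del Pezzo fibrations are flat. The proof compares two estimates for the number of rational curves through a point, and uses no classification of Fano threefolds.
\end{abstract}

\maketitle

\tableofcontents

\section*{INTRODUCTION}

Rational curves on a real algebraic variety restrict the topology of its real points. The oldest instance is the theorem of Comessatti \cite{Co}: an orientable component of the real locus of a smooth projective geometrically rational surface is a sphere or a torus. A component may be orientable, and it may be hyperbolic, but it cannot be both.

In dimension three, the role of rational surfaces is shared by the uniruled and the rationally connected varieties. Let $W$ be a smooth projective uniruled real threefold with $W(\R)$ orientable. Koll\'ar described the components of $W(\R)$, with finitely many exceptions and up to connected sums with $\PP^3(\R)$ and $S^1\times S^2$: they are Seifert manifolds, connected sums of lens spaces, torus bundles, or manifolds doubly covered by torus bundles \cite{KoN,KoII,KoIII,KoIV}. Hyperbolic manifolds were excluded by Viterbo and Eliashberg (see \cite{Kh}), and Sol manifolds were studied by Mangolte and Welschinger \cite{MW}. Conversely, every orientable Seifert manifold is a real component of a uniruled threefold \cite{HM}. So uniruledness says nothing about the base orbifold, and an analogue of Comessatti's theorem for this orbifold must be sought among rationally connected threefolds.

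Catanese and Mangolte found such an analogue for the rationally connected threefolds which are fibred by rational curves. Answering questions of Koll\'ar, they bounded the multiple fibres sharply and showed that the base orbifold is never both orientable and hyperbolic \cite{CM08,CM09}. The general case remained open; see \cite{Ma} for a survey. The difficulty is that the minimal model program may end with a Del Pezzo fibration or with a terminal Fano threefold, and the latter are not classified. To our knowledge it was not even known whether the product of a circle and a surface of genus two can be the real locus of a smooth projective rational threefold.

Our main result needs no fibration.

\begin{teo}\label{teo:main}
Let $W$ be a smooth projective real threefold which is rationally connected over $\C$, and assume that $W(\R)$ is orientable. Then every prime summand of every connected component of $W(\R)$ has a Seifert fibration with the following properties.
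\begin{enumerate}
\item The base orbifold is not both orientable and hyperbolic.
\item The multiplicities $n_1,\dots,n_k$ of the multiple fibres satisfy $\sum (1-1/n_i)\leq 2$. In particular $k\leq 4$.
\end{enumerate}
\end{teo}

The statement is sharp. All orientable spherical and flat manifolds occur \cite{KoIII}, and one of the flat ones has $k=4$. Nonorientable hyperbolic base orbifolds also occur \cite[Theorem 0.4]{CM09}.

\begin{cor}\label{cor:examples}
Let $W$ be as in Theorem~\ref{teo:main}. No circle bundle over an orientable surface of genus at least two is a connected summand of a component of $W(\R)$. A component which is an integral homology sphere is $S^3$ or a connected sum of Poincar\'e spheres.
\end{cor}

We deduce Theorem~\ref{teo:main} from the work of Catanese and Mangolte by showing that the topology of $W(\R)$ forces the fibration which they assumed.

\begin{teo}\label{teo:conic}
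Let $W$ be a smooth projective uniruled real threefold with $W(\R)$ orientable. If some component of $W(\R)$ has an aspherical prime summand which is not flat, then every minimal model program for $W$ over $\R$ ends with a conic bundle.
\end{teo}

Here is the idea of the proof. To a terminal Fano threefold, or to the fibre of a Del Pezzo fibration, we attach numbers $G_d$ which count rational curves of degree $d$ through a general point. Suppose that a real component $L$ has an aspherical summand. By counting holomorphic discs we show that $d!\,G_d$ is, up to sign, the constant term of $\Phi^d$, where $\Phi$ is a central element of the group ring of $\pi_1(L)$. If $L$ is not flat, $\Phi$ is a Laurent polynomial in one variable, and it follows that $d!\,G_d\geq c\,T^d d^{-1/2}$ for even $d$, where $T$ is the exponential growth rate. On the other hand, an intersection-theoretic argument with curves through two general points shows that $d!\,G_d/T^d$ decays faster than this.

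For monotone Lagrangian tori in smooth Fano varieties, the constant term formula is due to Tonkonog \cite{To}. We need it for other manifolds and for singular varieties, and we give a different proof. It uses the stabilizing divisors of Cieliebak and Mohnke \cite{CiM}, the description in \cite{FOOO} of the boundary of the space of discs, and Kontsevich's combinatorial model of cotangent classes \cite{Kon}. For smooth Fano varieties of dimension $n$, mirror symmetry predicts $d!\,G_d\sim c\,T^dd^{-n/2}$ for the nonzero terms; see \cite{GI} for the growth rate and \cite{CKV} for toric cases. Our estimate is weaker than this prediction, but it allows terminal singularities.

Section~\ref{sec:mmp} recalls the real minimal model program and smooths the real singular points. Section~\ref{sec:curves} contains the estimate for rational curves, and Section~\ref{sec:discs} the formula obtained from discs. The results stated above are proved in Section~\ref{sec:proofs}.

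%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Real Mori fibre spaces}\label{sec:mmp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we isolate the statement which has to be proved about Fano threefolds and Del Pezzo fibrations, and we prepare these varieties for the use of discs.

Let $Y$ be a real threefold with isolated singularities. Near a singular point, $Y(\R)$ is the cone over a closed surface, the link. We write $\overline{Y(\R)}$ for the \emph{topological normalization}, obtained by replacing each such cone with the disjoint union of the cones over the components of the link. With this convention isolated real points are discarded.

\begin{teo}[Koll\'ar {\cite[Section 1]{KoII}}]\label{teo:mmp}
Let $W$ be a smooth projective real threefold with $W(\R)$ orientable, and let $Y$ be the outcome of a minimal model program over $\R$. Then $K_Y$ is Cartier along $Y(\R)$, and $\overline{Y(\R)}$ is a closed orientable $3$-manifold. Moreover, $W(\R)$ is obtained from $\overline{Y(\R)}$ by taking connected sums of components with each other and with copies of $\PP^3(\R)$ and $S^1\times S^2$.
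\end{teo}

If $W$ is uniruled, then $Y$ carries a fibration of the following kind.

\begin{df}
An \emph{admissible fibration} is a surjective morphism $f\colon Y\to Z$ of normal projective real varieties, with connected fibres and $\dim Z\leq 2$, such that $Y$ is a terminal threefold, $-K_Y$ is $f$-ample, $K_Y$ is Cartier along $Y(\R)$, and $\overline{Y(\R)}$ is an orientable $3$-manifold.
\end{df}

The case $\dim Z=2$ is understood.

\begin{teo}[Koll\'ar, Catanese--Mangolte]\label{teo:cm}
Let $f\colon Y\to Z$ be admissible with $\dim Z=2$, and let $L$ be a component of $\overline{Y(\R)}$. Then $L$ is a Seifert manifold or a connected sum of lens spaces. If $L$ is aspherical and $Z$ is geometrically rational, then $L$ has a Seifert fibration with properties (1) and (2) of Theorem~\ref{teo:main}.
\end{teo}

The first assertion is \cite[Theorem 8.1]{KoIII}. The second is proved in \cite[Sections 3, 4]{CM08} and \cite[Sections 6, 7]{CM09}. The introductions of those papers state it for smooth threefolds, but the proofs pass to the present setting and are carried out there.

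Our task is to treat the two other cases.

\begin{teo}\label{teo:flat}
Let $f\colon Y\to Z$ be admissible with $\dim Z\leq 1$. If a component $L$ of $\overline{Y(\R)}$ has an aspherical prime summand, then $L$ is a flat manifold.
\end{teo}

For such a fibration, we fix a real embedding $Y\subset\PP^r$ by a divisor $-mK_Y+f^*A$, where $A$ is ample on $Z$ (and $A=0$ if $Z$ is a point). Let $J_0$ be the complex structure of $\PP^r(\C)$. We extend the cohomology class $f^*A$ to a neighbourhood of $Y(\C)$. The next lemma is a three-dimensional version of \cite[Lemma 4.4]{CM08}. The smoothing which it provides is not algebraic.

\begin{lem}\label{lem:smoothing}
For small $\varepsilon>0$ there are conjugation invariant compact sets $Y_\varepsilon\subset\PP^r(\C)$ and almost complex structures $J_\varepsilon$ on $\PP^r(\C)$, varying smoothly with $\varepsilon$, with the following properties.
\begin{enumerate}
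\item Outside small neighbourhoods of the real singular points of $Y$ we have $Y_\varepsilon=Y(\C)$ and $J_\varepsilon=J_0$. Inside them, $Y_\varepsilon$ is a smooth $J_\varepsilon$-complex submanifold.
\item As $\varepsilon\to0$, $J_\varepsilon$ tends smoothly to $J_0$, and $Y_\varepsilon$ tends to $Y(\C)$, smoothly away from $\Sing Y$.
\item $Y_\varepsilon\cap\PP^r(\R)$ is homeomorphic to $\overline{Y(\R)}$.
\item On the smooth part of $Y_\varepsilon$, the hyperplane class is $mc_1+f^*A$.
\end{enumerate}
\end{lem}

\begin{proof}
A real singular point is terminal and Gorenstein, hence an isolated hypersurface double point. So it has a real local equation $x^2=h(y,z,w)$. Let $B\subset\R^3$ be a small ball and put $R=\{h\geq0\}\cap\partial B$. The link is the double of $R$ along its boundary, and it is a union of spheres. Hence $R$ is either a possibly empty union of discs, or all of $\partial B$.

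In the first case we use the equation $x^2=h-\varepsilon$. On $\{h>0\}\cap B$ there is a vector field along which both $h$ and the distance to the origin increase \cite[\S 11]{Mi}. Hence $\{h\geq\varepsilon\}\cap B$ is homeomorphic to $R\times[0,1]$, and the new real locus consists of one ball for each component of the link. In the second case we use $x^2=h+\varepsilon$, whose real locus over $B$ consists of two balls.

We multiply $\varepsilon$ by an invariant cut-off function, equal to $1$ near the singular point. This defines $Y_\varepsilon$ and gives (3). Where the cut-off function varies, $Y_\varepsilon$ is smoothly close to a complex submanifold, so a small change of $J_0$ there gives (1) and (2). Finally, (4) holds outside the Milnor fibres $V$ which have been inserted. It therefore holds everywhere, because $H^2(V,\partial V)\cong H_4(V)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
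\section{Rational curves on terminal Fano varieties}\label{sec:curves}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section takes place over $\C$. Let $F$ be a projective variety of dimension $n\in\{2,3\}$ with terminal singularities, such that $H=-K_F$ is ample. Degrees of curves are taken with respect to $H$. They are integers for curves in the smooth locus $F_{\reg}$, but may be fractions in general. We embed $F$ by a multiple of $H$, and work inside the spaces of genus zero stable maps to the ambient projective space.

Let $x,y\in F$ be general points. Consider the maps $\PP^1\to F_{\reg}$ of degree $d$ which have, respectively, one marked point mapping to $x$, two marked points of which the first maps to $x$, or two marked points mapping to $x$ and $y$. We denote the closures of these three loci by
$$
M_d(x),\qquad M_d(x,\cdot),\qquad M_d(x,y).
$$
Curves through a general point are free, so these spaces are empty or of pure dimension $d-2$, $d-1$ and $d-n-1$. Let $\psi_i$ be the cotangent class at the $i$-th marked point and $H_i$ the pull-back of $H$ by evaluation at that point. We set
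$$
G_d=\int_{M_d(x)}\psi_1^{d-2},\qquad Q_d=\int_{M_d(x,y)}\psi_1^{d-n-1},\qquad p_d=d!\,G_d .
$$
The integrals are taken against ordinary fundamental classes of stacks. Our goal is the following estimate.

\begin{prop}\label{prop:growth}
We have $G_d>0$ for some even $d\geq4$. Suppose that $p_d>0$ for all large even $d$, and that $p_{d+2}/p_d\to T^2$ as $d\to\infty$ through even values, with $0<T<\infty$. Then
$$
\sum_{d\ \mathrm{even}}\frac{p_d}{T^d\sqrt d}<\infty .
$$
\end{prop}

\subsection*{Divisor classes}
We use three standard facts.

First, $\psi_i$ is nef on any family in which the $i$-th point has constant image. Indeed, over a complete curve, consider the component carrying that point. If it is nonconstant, the marked section is contracted and the Hodge index theorem applies. Otherwise $\psi_i$ comes from a space of stable pointed rational curves.

Second, on the space of two-pointed stable maps of degree $d$, let $\Delta(e)$ be the boundary divisor where a node separates the marked points and the side of the second point has degree $e$. By \cite[Theorem 1]{LP},
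\begin{equation}\label{eq:LP}
d\,\psi_1=H_2-H_1+\sum_e e\,\Delta(e),\qquad \psi_1+\psi_2=\sum_e\Delta(e).
\end{equation}

Third, each irreducible component $M'$ of $M_d(x,\cdot)$ is the universal curve over a component $M''$ of $M_d(x)$. The string and divisor equations give
\begin{equation}\label{eq:string}
\int_{M'}\psi_1^{d-1}=\int_{M''}\psi_1^{d-2}=\frac1d\int_{M'}\psi_1^{d-2}H_2 .
\end{equation}

\subsection*{Degenerate curves}
Fix a resolution $\tilde F\to F$ which is an isomorphism over $F_{\reg}$ and whose exceptional set is a divisor. The \emph{index} $c(C)$ of a nonconstant rational curve $C$ is the anticanonical degree of its lift to $\tilde F$. It is an integer. Since $F$ is terminal, $c(C)\leq\deg C$, with equality exactly when $C$ lies in $F_{\reg}$.

Once a bound on the degree is fixed, there is a proper closed set $V\supset\Sing F$ such that every rational curve not contained in $V$ has a free lift \cite[II.3]{Ko96}. Take a stable map whose marked points lie outside $V$. Delete the components which map into $V$, and separate the branches of the nodes which lie over $V$. We call the remaining connected pieces the \emph{clusters} of the stable map. The index of a cluster is the sum of the indices of its nonconstant components, and it is positive.

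\begin{lem}\label{lem:cluster}
Clusters of index $c$ with $s$ nodes and one marked point at $x$ form a family of dimension at most $c-2-s$. Those with two marked points at $x$ and $y$ form a family of dimension at most $c-n-1-s$. A cluster determines the points where the rest of the curve is attached to it, up to finitely many choices.
\end{lem}

\begin{proof}
The lift of a cluster is a tree of free or constant curves, so it is unobstructed. With $j$ marked points, it moves in a stratum of dimension $c+n-3+j-s$. Prescribing general images for the marked points lowers this by $jn$. The points of attachment lie on nonconstant components and map to $V$, and there are finitely many such points.
\end{proof}

Now fix a degree $D$ and put $M=M_D(x,y)$. Whenever the exponents are nonnegative, we define
$$
N_b=\int_M\psi_1^{D-n-1-b}\psi_2^b,\qquad
\Delta_b(e)=\int_M\psi_1^{D-n-2-b}\psi_2^b\cdot\Delta(e).
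$$
Thus $N_0=Q_D$. All these numbers are nonnegative, since the $\psi_i$ are nef and no component of $M$ lies in the boundary. As $H_1=H_2=0$ on $M$, equation \eqref{eq:LP} gives
\begin{equation}\label{eq:N}
D\,N_b=\sum_e e\,\Delta_b(e),\qquad N_{b+1}\leq\sum_e\Delta_b(e).
\end{equation}

\begin{lem}\label{lem:boundary}
The boundary terms have the following properties.
\begin{enumerate}
\item $\Delta_b(e)=0$ unless $e=b+1$ or $e\geq b+2$.
\item $(b+2)\,\Delta_{b+1}(b+2)\leq D\,\Delta_b(b+2)$.
\item If $e=b+n+1\leq D-2$, then $\Delta_b(e)\geq G_{D-e}\,Q_e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Gamma$ be an irreducible component of $\Delta(e)\cap M$ which contributes to $\Delta_b(e)$, and let $C$ be its general member. The class $\psi_i$ is pulled back from the moduli of the component $C_i$ carrying the $i$-th marked point, taken with all its special points. Hence the pair $(C_1,C_2)$ varies in dimension $\dim\Gamma=D-n-2$, and $C_2$ varies in dimension at least $b$.

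Suppose that the indices of the clusters of $C$ add up to $D$. Then all nonconstant components are free curves in $F_{\reg}$, so $C$ is unobstructed. Since $\Gamma$ is a divisor, $C=C_1\cup C_2$ has a single node. Thus $e$ is an integer and $b\leq\dim M_e(y,\cdot)=e-1$. In this case we call $\Gamma$ \emph{ordinary}.

Otherwise the indices add up to at most $D-1$. If the two marked points were in the same cluster, this cluster would have a node. By Lemma~\ref{lem:cluster} it would vary in dimension at most $D-n-3$, which is too small. So they lie in two clusters, which together vary in dimension at most $D-5-s$, where $s$ is their total number of nodes. This forces $n=3$ and $s=0$. Hence $C_2$ is itself a cluster, and $b\leq c(C_2)-2\leq e-2$.

(2) Put $e=b+2$. By the above, only ordinary components $\Gamma$ contribute to $\Delta_{b+1}(e)$. After normalization, such a $\Gamma$ maps to $M_{D-e}(x,\cdot)$ and to $M_e(y,\cdot)$, the free point being the node. Let $H_0$ be the pull-back of $H$ by evaluation at the node. By \eqref{eq:LP} on the first space, $(D-e)\psi_1-H_0$ is effective on $\Gamma$, since the side of $x$ is generically irreducible. Using \eqref{eq:string} on the second space and the projection formula, we obtain, with $a=D-n-1-e$,
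$$
e\int_\Gamma\psi_1^a\psi_2^{e-1}=\int_\Gamma\psi_1^a\psi_2^{e-2}H_0\leq(D-e)\int_\Gamma\psi_1^{a+1}\psi_2^{e-2}.
$$
We sum over the ordinary $\Gamma$. The other components contribute nonnegatively to $\Delta_b(e)$.

(3) Consider the unions of two curves in $F_{\reg}$, one of degree $D-e$ through $x$ and one of degree $e$ through $y$. They are unobstructed, so they fill components of $\Delta(e)\cap M$. The projection to $M_{D-e}(x,\cdot)$ has general fibre $M_e(z,y)$, where the node $z$ is a general point of $F$. The exponent of $\psi_1$ is $D-e-1$, the dimension of the base. By \eqref{eq:string} these components contribute at least $G_{D-e}Q_e$.
\end{proof}

The next lemma is where rational connectedness enters.

\begin{lem}\label{lem:Q}
We have $(H^n)\,Q_d\leq d^nG_d$ for all $d\geq n+1$. There is an even $d_0\geq4$ with $Q_{d_0}>0$, and then
$$
Q_d\geq d^{\,n-d_0}\,Q_{d_0}\,G_{d-d_0}\qquad\text{for } d\geq d_0+2 .
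$$
\end{lem}

\begin{proof}
The number $(H^n)Q_d$ is the integral of $\psi_1^{d-n-1}H_2^n$ over $M_d(x,\cdot)$. There both classes are nef, and $d\psi_1-H_2$ is effective by \eqref{eq:LP}. With \eqref{eq:string} this gives the first inequality.

The smooth locus of $F$ contains a very free rational curve. For $n=2$ this is classical. For $n=3$ it is a theorem of Jovinelly, Lehmann and Riedl \cite{JLR1,JLR2}; see also \cite{Xu}. A general deformation of a double cover of this curve is very free, has even degree $d_0\geq4$, and is birational onto its image \cite[II.3.14]{Ko96}. Hence some component of $M_{d_0}(x,y)$ maps generically finitely to the Chow variety. On it, the divisor $\mathcal H$ of curves meeting a linear space of codimension two is nef and big. By \cite[\S 2.2]{Pa}, when $H_1=0$ a positive multiple of $\psi_1$ is the sum of $\mathcal H$ and an effective boundary divisor. So $\psi_1$ is nef and big on this component, and $Q_{d_0}>0$.

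For the last inequality take $D=d$. By \eqref{eq:N} and Lemma~\ref{lem:boundary}(1), we have $dN_b\geq N_{b+1}$ and $dN_b\geq\Delta_b(d_0)$. For $b=d_0-n-1$ this yields $d^{\,b+1}N_0\geq\Delta_b(d_0)$, and Lemma~\ref{lem:boundary}(3) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
The first assertion follows from Lemma~\ref{lem:Q}. For the second, let $D$ be large and even, and put
$$
\nu_b=\frac{b!\,N_b}{D^{b+n}G_D},\qquad
\delta_b(e)=\frac{(b+1)!\,\Delta_b(e)}{D^{b+n+1}G_D}.
$$
Then \eqref{eq:N} and Lemma~\ref{lem:boundary}(2) become
$$
(b+1)\nu_b=\sum_e e\,\delta_b(e),\qquad \nu_{b+1}\leq\sum_e\delta_b(e),\qquad \delta_{b+1}(b+2)\leq\delta_b(b+2).
$$
It follows that
$$
(b+1)(\nu_b-\nu_{b+1})\geq\sum_e(e-b-1)\,\delta_b(e).
$$
By Lemma~\ref{lem:boundary}(1), every coefficient $e-b-1$ which occurs is either $0$ or at least $1$. In particular $\nu_b$ is nonincreasing. Applying the inequality to $b$ and to $b+1$, we find
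\begin{align*}
(b+2)(\nu_b-\nu_{b+1})&\geq\delta_b(b+2)+\delta_b(b+n+1),\\
(b+2)(\nu_{b+1}-\nu_{b+2})&\geq\nu_{b+2}-\delta_{b+1}(b+2).
\end{align*}
Their sum gives $(b+2)\nu_b\geq(b+3)\nu_{b+2}+\delta_b(b+n+1)$. Since $(b+3)^2\geq(b+2)(b+4)$, we get
$$
\frac{\delta_b(b+n+1)}{\sqrt{b+2}}\leq\sqrt{b+2}\;\nu_b-\sqrt{b+4}\;\nu_{b+2}.
$$
The right-hand side telescopes, and $\nu_1\leq\nu_0\leq1/(H^n)$ by Lemma~\ref{lem:Q}. So, for every fixed $B$ and all large even $D$,
$$
\sum_{b\leq B}\frac{\delta_b(b+n+1)}{\sqrt{b+2}}\leq\frac4{(H^n)} .
$$
We keep the terms in which $e=b+n+1$ is even. By Lemma~\ref{lem:boundary}(3) and the hypothesis on $p_d$,
$$
\delta_b(e)\geq(e-n)!\,Q_e\,\frac{G_{D-e}}{D^eG_D}\longrightarrow\frac{(e-n)!\,Q_e}{T^e}\qquad(D\to\infty).
$$
Letting first $D$ and then $B$ tend to infinity, we see that the series $\sum_{e\ \mathrm{even}}(e-n)!\,Q_e\,T^{-e}e^{-1/2}$ converges. By Lemma~\ref{lem:Q}, $(e-n)!\,Q_e\geq\frac12Q_{d_0}\,p_{e-d_0}$ for large $e$. The proposition follows.
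\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Holomorphic discs with boundary on the real locus}\label{sec:discs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We return to the situation of Theorem~\ref{teo:flat}. Let $F$ be a very general complex fibre of $f$. It is a Del Pezzo surface or the threefold $Y_\C$, and we write $G_d$ for its numbers from Section~\ref{sec:curves}. Put $\pi=\pi_1(L)$. For $\Phi=\sum a_\gamma\gamma\in\Q[\pi]$, we write $\tau(\Phi)=a_1$ and $\Phi^*=\sum a_\gamma\gamma^{-1}$. This section proves the following formula.

\begin{prop}\label{prop:period}
There is a central element $\Phi\in\Q[\pi]$ with $\Phi^*=\pm\Phi$ such that
$$
d!\,G_d=|\tau(\Phi^d)|\qquad\text{for all } d\geq3 .
$$
\end{prop}

We fix an orientation and a spin structure on $L$. Collapsing the other summands gives a map of degree one from $L$ to its aspherical summand. Hence there is a class $\alpha\in H^3(\pi;\Q)$ with $\int_L\alpha=1$. This is the only use of asphericity in this section.

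\subsection*{The spaces of discs}
By Lemma~\ref{lem:smoothing} we regard $L$ as a real component of $Y_\varepsilon$. It misses the finite set $\Sing Y_\varepsilon$. The \emph{degree} of a sphere in $Y_\varepsilon$ is its degree in $\PP^r$ divided by $m$. The sphere is \emph{vertical} if $f^*A$ vanishes on it. A disc with boundary on $L$ and its conjugate form a sphere. We give the disc half the degree of this sphere, and call it vertical if the sphere is vertical.

By Lemma~\ref{lem:smoothing}(4), a vertical disc of degree $d$ which avoids $\Sing Y_\varepsilon$ has Maslov index $2d$. Since $L$ is orientable, $d$ is then an integer.

Let $S\subset\PP^r$ be a very general hypersurface of large even degree, defined by a positive real form. It contains no rational curve \cite{Cl}, and its preimage under any nonconstant map $\PP^1\to\PP^r$ has at least three points \cite{PR}. It is transverse to $Y$ and misses $\Sing Y$. We take the neighbourhoods in Lemma~\ref{lem:smoothing} disjoint from $S$. Put $q=m\deg S$, so that a disc of degree $d$ has intersection number $\ell=qd$ with $S$.

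Let $\sD_\ell$ be the space of stable nodal discs with $\ell$ numbered interior points. We include the limits in which the boundary circle has shrunk to a point $z_0$. This is a compact oriented manifold with corners of dimension $2\ell-3$, and
$$
\partial\sD_\ell=\overline M_{0,\ell+1}\sqcup\partial'\sD_\ell .
$$
On the first part the boundary has shrunk. On the second there is at least one boundary node.

We use almost complex structures $J=(J_z)$ on $\PP^r(\C)$ which depend on the point $z$ of the domain. They preserve the tangent spaces of $Y_\varepsilon$, and equal $J_0$ near $S$ and near $\Sing Y_\varepsilon$. We require them to be coherent in the sense of \cite[\S 3]{CiM}, applied to the double of the domain. This means that $J_z=J_\varepsilon$ near the special points, and that $J_z$ depends only on the component containing $z$, with its special points and the distribution of the labels among them.

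For each $d$ we take $\varepsilon$ and $J-J_0$ small enough. Gromov compactness in $(\PP^r(\C),\PP^r(\R))$, applied as $(\varepsilon,J)\to(0,J_0)$, then shows the following. A nonconstant holomorphic sphere, respectively disc, of degree at most $d$ in $Y_\varepsilon$ meets $S$ in a finite set of at least three, respectively two, points. Moreover $f^*A$ is nonnegative on it. Consequently, limits of vertical discs whose intersections with $S$ are all marked have stable domains and vertical components.

\begin{df}
Consider the vertical $J$-holomorphic discs of degree $d$ in $Y_\varepsilon\setminus\Sing Y_\varepsilon$ whose boundary is a contractible loop in $L$, with $\ell=qd$ numbered points mapping to $S$. Take the closure of this set in the space of stable maps. Identify two elements if they agree after each tree of constant spheres over $S\cup\Sing Y_\varepsilon$ has been collapsed to a point. We call the resulting space $\sM_d$. An element is \emph{degenerate} if it has an interior node or meets $\Sing Y_\varepsilon$.
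\end{df}

The equivalence relation is closed, so $\sM_d$ is compact and metrizable.

We use the following standard analytic results. For generic coherent $J$, the nonconstant components of a stable domain can be perturbed independently so that they are regular and all incidence and tangency conditions are transverse; see \cite[\S\S 5, 6]{CiM}, and \cite{CW} for discs. Regular configurations can be glued, both at boundary nodes and at a shrunken boundary, and a spin structure on $L$ orients all the resulting spaces \cite[Chapters 7, 8]{FOOO}. At a corner, the orientation is that of the fibre product, up to a sign which depends only on the planar tree. At a shrunken boundary, it is given by the complex orientation and the orientation of $L$, up to a fixed sign.

\begin{lem}\label{lem:moduli}
Let $J$ be generic. Let $k$ denote the number of boundary nodes, with $k=1$ when the boundary has shrunk.
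\begin{enumerate}
\item The nondegenerate elements of $\sM_d$ form an oriented topological manifold with corners of dimension $2d$, in which $k$ is the codimension of the corner.
\item The degenerate elements with given $k$ form a set of dimension at most $2d-k-2$.
\item Each boundary node divides an element of $\sM_d$ into two parts whose degrees are positive integers.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the results just recalled.

For (2), resolve the singular points of $Y_\varepsilon$, near which $J$ is integrable. Each nonconstant component lifts to the resolution, and we apply transversality there. Let $c$ be the Chern number of the lift, or half its Maslov index in the case of a disc. As in Section~\ref{sec:curves}, $c$ is an integer which is at most the degree, and it is smaller if the component meets $\Sing Y_\varepsilon$. For constant components put $c=0$.

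In complex dimension three, a component with $a$ interior and $b$ boundary special points moves in real dimension $2c+2a+b$. We omit the collapsed trees. This is possible because, by coherence, the equation on the other components does not involve their moduli. Subtracting the conditions from the freedom of the special points, we find the following net contributions.
\begin{itemize}
\item A marked point, which maps to $S$, contributes $2-2=0$.
\item A boundary node, or the point $z_0$, contributes $2-3=-1$.
\item An interior node over a smooth point contributes $4-6=-2$.
\item At a node or collapsed tree over a singular point, each branch must meet the exceptional divisor, and contributes $2-2=0$.
\item A collapsed tree over $S$ with $s\geq2$ adjacent branches contributes at most $2s-6(s-1)\leq-2$. If $s=1$, the tree carries at least two marked points. The branch is then tangent to $S$, and contributes at most $-2$.
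\end{itemize}
We have $\sum c\leq d$, and $\sum c\leq d-1$ if the map meets $\Sing Y_\varepsilon$. So each of the countably many degenerate strata lies in a manifold of dimension at most $2d-k-2$.

For (3), approximate the given element by a disc in the smooth locus. Cut this disc along a short arc near the node, and close up the two halves in a small neighbourhood of a point of $L$. We get two continuous vertical discs in the smooth locus, so their degrees are integers. They are positive because, by stability, each half contains a marked point.
\end{proof}

Let $\partial^0\sM_d$ be the locus where the boundary has shrunk, and $\partial'\sM_d$ the locus where there is a boundary node. These are disjoint closed sets. We use \v Cech cohomology with rational coefficients. Removing a closed set of codimension two does not change the compactly supported cohomology in top degree. So Lemma~\ref{lem:moduli} lets us integrate classes of degree $2d-1$ over both sets, and Stokes' formula holds:
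\begin{equation}\label{eq:stokes}
\int_{\partial^0\sM_d}\xi+\int_{\partial'\sM_d}\xi=0\qquad\text{for all }\xi\in H^{2d-1}(\sM_d).
\end{equation}

\subsection*{Discs of degree one}
Consider vertical discs of degree one with arbitrary boundary loop, with $q$ numbered points on $S$ and one marked boundary point. The proof of Lemma~\ref{lem:moduli} applies to them and to generic one-parameter families of data $(\varepsilon,J)$. They form an oriented $3$-manifold. No boundary node occurs in its closure, since one side would have degree zero and be unstable. The degenerate elements have dimension at most one, and at most two in a one-parameter family.

For a generic base point $x\in L$ and $\gamma\in\pi$, let $q!\,a_\gamma$ be the signed number of these discs whose boundary point maps to $x$ and whose boundary loop is in the class $\gamma$. We define
$$
\Phi=\sum_\gamma a_\gamma\gamma .
$$
The sum is finite by compactness. By the dimensions just given, the numbers $a_\gamma$ do not change when $(\varepsilon,J)$ varies, or when $x$ moves along a path. Moving $x$ around a loop $g$ gives $a_{g\gamma g^{-1}}=a_\gamma$, so $\Phi$ is central.

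Complex conjugation takes the discs for $J$ to the discs for the conjugate structure, and reverses their boundary loops. It changes orientations by a sign which depends only on the Maslov index and the number of marked points \cite{FOOO2}. Hence $\Phi^*=\pm\Phi$.

\subsection*{Two cohomology classes}
Take an element of $\sD_\ell$ and walk once around its boundary. Each marked point determines an interior point of a disc component, namely itself or the root of its tree of spheres, and so a harmonic measure on the boundary. The average of these $\ell$ measures makes the circuit an oriented circle of length one. Arcs of measure zero are collapsed; they belong to components on which our maps are constant. When the boundary shrinks to $z_0$, this circle becomes the circle of tangent directions at $z_0$. We obtain a circle bundle over $\sD_\ell$, whose Euler class $\eta$ restricts to $\pm\psi_0$ on $\overline M_{0,\ell+1}$.

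The construction does not involve the moduli of the collapsed trees, so it also gives a circle bundle over $\sM_d$. We again write $\eta$ for its Euler class. The total space maps to $L$, and each fibre maps to a contractible loop. The pull-back of the universal cover of $L$ therefore descends to a covering of $\sM_d$ with group $\pi$. Through this covering, $\alpha$ defines a class in $H^3(\sM_d)$. Wherever the circle bundle has a section, or the loops are constant, this class is the pull-back of $\alpha|_L$ by evaluation.

We shall apply \eqref{eq:stokes} to $\xi=\alpha\,\eta^{d-2}$, with $d\geq3$.

\begin{lem}\label{lem:sphere}
If $\varepsilon$ and $J-J_0$ are small enough, then
$$
\int_{\partial^0\sM_d}\alpha\,\eta^{d-2}=\pm\,\ell!\,G_d .
$$
\end{lem}

\begin{proof}
The class $\psi_0$ is the pull-back of the hyperplane class by Kapranov's morphism $\kappa\colon\overline M_{0,\ell+1}\to\PP^{\ell-2}$ \cite{Ka}. The value of $\kappa$ depends only on the component containing $z_0$, with its special points and the distribution of the labels among them. Up to sign, the integral is the intersection number of
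$$
(\mathrm{ev}_0,\kappa)\colon\partial^0\sM_d\longrightarrow L\times\PP^{\ell-2}(\C)
$$
with $\{x\}\times\Lambda$, where $\Lambda$ is a linear space of codimension $d-2$. We take $x\in L$ outside the neighbourhoods of Lemma~\ref{lem:smoothing} and very general in $Y$. This is possible since countably many proper subvarieties cannot cover an open subset of $L$. We may take $F$ to be the fibre through $x$.

Consider first the algebraic problem: stable maps of degree $d$ to $F$, with $z_0$ mapping to $x$ and with $\ell$ numbered points marking the intersections with $S$. Call such a map \emph{good} if it is an irreducible curve in $F_{\reg}$ transverse to $S$. A general free curve is transverse to $S$, so the good maps cover a dense open subset of $M_d(x)$ with degree $\ell!$.

The image under $\kappa$ of the other maps has dimension at most $d-3$. Indeed, the value of $\kappa$ is determined, up to finitely many choices, by the cluster through $x$ of the underlying one-pointed map. If that map is reducible or meets $\Sing F$, the cluster has a node or has index at most $d-1$, and Lemma~\ref{lem:cluster} applies. The remaining maps are tangent to $S$, and they lie over a nowhere dense closed subset of $M_d(x)$.

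Hence, for general $\Lambda$, all algebraic solutions are good, and they are cut out transversally. Their number is the integral of $\psi_0^{d-2}$ over the closure of the good locus. Since $x\notin S$, the class $\psi_0$ is pulled back from $M_d(x)$, and this number is $\ell!\,G_d$.

As $(\varepsilon,J)\to(0,J_0)$, the solutions in $\partial^0\sM_d$ accumulate only at algebraic solutions, by Gromov compactness. The latter are regular and avoid $\Sing Y$. By the implicit function theorem, each of them deforms to exactly one solution, and all these have the same sign.
\end{proof}

\begin{lem}\label{lem:broken}
We have
$$
\int_{\partial'\sM_d}\alpha\,\eta^{d-2}=\pm\frac{\ell!}{d!}\,\tau(\Phi^d).
$$
\end{lem}

\begin{proof}
We show that $\eta$ comes from a finite complex of dimension $2d-4$, and then compare $\partial'\sM_d$ with $\partial'\sD_d$.

\emph{Step 1: a complex of trees.} Let $K$ be the space of planar trees with positive edge lengths of sum one, in which the labels $1,\dots,d$ are distributed among the vertices and every unlabelled vertex is at least trivalent. An edge is contracted when its length tends to zero. The cells of $K$ correspond to the corners of $\partial'\sD_d$.

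The top cells are the trivalent trees with $d$ singly labelled leaves. They have $2d-3$ edges, so $\dim K=2d-4$. In a cell of codimension one, the tree has either one unlabelled vertex of valence four or one singly labelled vertex of valence two. Such a cell is a face of exactly two top cells. Crossing faces of the first kind connects all trees with a given cyclic order of the leaves, and crossing faces of the second kind can transpose any two adjacent leaves. So all top cells are connected through such faces, and $\dim H^{2d-4}(K)\leq1$. The same bound holds for the quotient $\bar K=K/\mathfrak S_d$, in which a vertex remembers only its number of labels.

Walking around the tree defines an equivariant circle bundle over $K$. Let $\eta_K\in H^2(\bar K)$ be its rational Euler class.

\emph{Step 2: the map to $\bar K$.} Let $\widehat\sM$ be the space of pairs $(u,t)$, where $u\in\partial'\sM_d$ and $t$ assigns nonnegative numbers of sum one to the boundary nodes of $u$. We topologize it by indexing a node with the partition of the labels which it defines, and extending $t$ by zero. The projection $\widehat\sM\to\partial'\sM_d$ is proper and its fibres are simplices. By the Vietoris--Begle theorem it induces an isomorphism in cohomology.

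To $(u,t)$ we attach the dual tree of the boundary nodes of $u$, with edge lengths $t$. We weight each vertex by the degree of the corresponding part of $u$, sphere bubbles included. By Lemma~\ref{lem:moduli}(3) the weights are nonnegative integers of sum $d$. A vertex of weight zero carries no marked point, so it is at least trivalent. We obtain a continuous map $\widehat\sM\to\bar K$.

The pull-back of $\eta_K$ is $\eta$. Indeed, the boundary circuit passes twice through the $i$-th node. For $s\in[0,1]$, insert an arc of length $st_i/2$ at each passage, and multiply all other lengths by $1-s$. This deforms one circle bundle into the other.

The same construction applies to $\partial'\sD_d$. It gives a space $\widehat\sD$ with maps $\widehat\sD\to K\to\bar K$.

\emph{Step 3: counting.} Choose a point in a top cell of $\bar K$ with pairwise distinct edge lengths, and let $\theta\in H^{2d-4}(\bar K)$ be its dual class. Near a corner of codimension $k$, the boundary of a manifold with corners is the product of the corner and $\partial[0,\infty)^k$. Step 2 replaces the vertex of the second factor by a $(k-1)$-simplex. So the integral of a class multiplied by $\theta$ is, up to sign, its integral over the fibre above the chosen point.

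In $\widehat\sD$ this fibre consists of $d!$ points. They have the same sign, because relabelling preserves the orientation of $\sD_d$. Thus $\int_{\partial'\sD_d}\theta=\pm d!$, and $\theta$ spans $H^{2d-4}(\bar K)$. On the other hand, Stokes' formula on $\sD_d$ gives
$$
\int_{\partial'\sD_d}\eta^{d-2}=\pm\int_{\overline M_{0,d+1}}\psi_0^{d-2}=\pm1 .
$$
Therefore $\eta_K^{d-2}=\pm\theta/d!$.

In $\widehat\sM$ the fibre consists of the following configurations: a fixed trivalent tree of constant discs is mapped to a point of $L$, and $d$ discs of degree one are attached to it, whose boundary classes satisfy $\gamma_1\cdots\gamma_d=1$. This fibre has dimension three, and its degenerate part has dimension at most one. The integral of $\alpha$ over it is the degree of its evaluation map to $L$, which we compute at a generic point. There are $\ell!/(q!)^d$ ways of distributing the labels among the $d$ discs, so this degree is
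$$
\pm\frac{\ell!}{(q!)^d}\sum_{\gamma_1\cdots\gamma_d=1}\ \prod_{i=1}^d q!\,a_{\gamma_i}=\pm\,\ell!\,\tau(\Phi^d).
$$
This is the integral of $\alpha\,\theta$ over $\partial'\sM_d$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:period}]
The element $\Phi$ does not depend on $(\varepsilon,J)$, so it is the same for every $d$. By \eqref{eq:stokes} and Lemmas~\ref{lem:sphere} and~\ref{lem:broken}, we have $d!\,G_d=\pm\tau(\Phi^d)$. Finally $G_d\geq0$, since $\psi_1$ is nef.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Seifert manifolds in rationally connected threefolds}\label{sec:proofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now compare Propositions~\ref{prop:growth} and~\ref{prop:period}. For the facts on $3$-manifolds which we use, including geometrization and the Seifert fibre space theorem, we refer to \cite{AFW}.

\begin{proof}[Proof of Theorem~\ref{teo:flat}]
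Let $\Lambda\subset\pi$ be the subgroup generated by the support of $\Phi$. Since $\Phi$ is central, the elements of its support have finite conjugacy classes. So $\Lambda$ is centralized by a subgroup of finite index in $\pi$.

If $L$ is not prime, then $\pi$ is the free product of an infinite group and a nontrivial group. All its nontrivial conjugacy classes are infinite, so $\Lambda=1$. If $L$ is prime, it is aspherical and $\pi$ is torsion free. The centre of $\Lambda$ has finite index, so its commutator subgroup is finite by Schur's theorem, and hence trivial. In both cases $\Lambda$ is free abelian.

Suppose that $\Lambda$ has rank at most one. Then $\Phi$ is a Laurent polynomial in one variable, possibly constant. Since $\Phi^*=\pm\Phi$, its values on the unit circle are all real or all purely imaginary. For even $d\geq4$, Proposition~\ref{prop:period} gives
$$
p_d=\frac1{2\pi}\int_0^{2\pi}|\Phi(e^{it})|^d\,dt .
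$$
By the first assertion of Proposition~\ref{prop:growth}, $\Phi\neq0$. Let $T>0$ be the maximum of $|\Phi|$ on the circle. Then $p_{d+2}/p_d\to T^2$. Near a point $t_0$ where the maximum is attained, we have $|\Phi(e^{it})|\geq T(1-C(t-t_0)^2)$. Integrating over $|t-t_0|\leq d^{-1/2}$, we obtain
$$
p_d\geq c\,T^dd^{-1/2}
$$
for some $c>0$ and all large even $d$. The series in Proposition~\ref{prop:growth} then diverges like the harmonic series, a contradiction.

So $\Lambda$ has rank at least two. Then $L$ is aspherical, and it has a finite cover $L'$ whose fundamental group has $\Z^2$ in its centre. This cover is Seifert fibred, and the group of its base orbifold has infinite centre. Hence the base is Euclidean, and $L'$ is flat or a Nil manifold. The group of a Nil manifold has centre of rank at most one. So $L'$ is flat, and so is $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:conic}]
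Let $N$ be an aspherical prime summand which is not flat. Since $W$ is uniruled, any minimal model program over $\R$ ends with a Mori fibre space $f\colon Y\to Z$. By Theorem~\ref{teo:mmp}, $f$ is admissible. By the same theorem and the uniqueness of prime decompositions, $N$ is a prime summand of a component $L$ of $\overline{Y(\R)}$. If $\dim Z\leq1$, then $L$ is flat by Theorem~\ref{teo:flat}, so $N=L$ is flat. Hence $\dim Z=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
Let $N$ be a prime summand. If $N$ is not aspherical, it is $S^1\times S^2$ or a spherical manifold. These manifolds, and the flat ones, are Seifert fibred over orbifolds of nonnegative Euler characteristic. For them (1) and (2) are automatic.

Suppose now that $N$ is aspherical and not flat. By the previous proof, $N$ is a summand of a component $L$ of $\overline{Y(\R)}$, for an admissible fibration $Y\to Z$ over a surface. The surface $Z$ is dominated by a rationally connected variety, so it is geometrically rational. By Theorem~\ref{teo:cm}, $L$ is a Seifert manifold or a connected sum of lens spaces. Since it has an aspherical summand, it is a prime Seifert manifold, and $L=N$. The second assertion of Theorem~\ref{teo:cm} gives (1) and (2).
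\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
A circle bundle over an orientable surface of genus at least two is prime and has a unique Seifert fibration. This fibration violates (1).

A prime summand of an integral homology sphere is an integral homology sphere. If it is Seifert fibred, the base is a sphere and the multiplicities are pairwise coprime. By (2), either there are at most two multiple fibres or the multiplicities are $2,3,5$. These cases give $S^3$ and the Poincar\'e sphere, with either orientation.
\end{proof}

\begin{oss}
As in \cite{KoIII,CM08,CM09}, we assume that the whole of $W(\R)$ is orientable, because Theorem~\ref{teo:mmp} is used in that form. We do not treat an orientable component accompanied by nonorientable ones. Nor do we determine which connected sums of the permitted prime manifolds occur.
\end{oss}

\end{document}
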